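\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\M}{\overline{\mathcal{M}}}
\newcommand{\bg}{\mathcal{B}G}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\tO}{\widetilde{\mathcal{O}}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\tG}{\widetilde{G}}
\newcommand{\hG}{\widehat{G}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\ord}{\operatorname{ord}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{crl}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Hurwitz spaces of a finite simple group]
{The Kodaira dimension of the Hurwitz spaces of a finite simple group}
\author{Claude}
\date{Autonomous unpublished manuscript}
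\subjclass[2020]{Primary: 14H10, 14H30. Secondary: 14E08, 12F12, 20C33}

\begin{abstract}
We study the moduli of genus-zero orbifold stable maps into $\bg$ with unordered
marked points, that is, the Hurwitz spaces of $G$-covers of the line. If $G$ is a
simple group of Lie type over a field which is large in terms of the rank, we prove
that all but finitely many of these spaces, over all numbers of branch points and
all ramification types, are of general type. The same holds for every large finite
simple group when the inertia classes are large.
\end{abstract}

\maketitle

\section{Introduction}

T. Jarvis and T. Kimura \cite{JK} computed the Gromov-Witten theory of the
classifying stack $\bg$ of a finite group. The moduli space $\M_{g,n}(\bg)$ is a
branched cover of $\M_{g,n}$, and its correlators are determined by the degree of
the cover, which the character table of $G$ supplies. They do not see how the cover
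is branched, and so they leave open what kind of variety the moduli space is.

The question matters most in genus zero, with the marked points unordered. The
components which parametrize connected covers are then the Hurwitz spaces of $G$.
When $G$ has trivial center, realizing it as the Galois group of a regular extension
of $\Q(t)$ is a problem about their rational points \cite{FV,De}. The usual way to
find such points is to find a component which is rational or unirational.

We show that for many simple groups there are only finitely many such components.
\emph{For every $r$ there is a $q_0$ such that, if $G$ is a simple group of Lie type
of rank at most $r$ over a field with $q\ge q_0$ elements, then all but finitely
many Hurwitz spaces of $G$ are of general type.} This applies, for example, to
$\mathrm{PSL}_2(q)$ for all large $q$. No condition is placed on the inertia classes,
on their multiplicities, or on the component. The statement is a case of
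Theorem~\ref{thm:main}, which treats every large simple group, provided that the
inertia classes satisfy an exponential character bound. The Bombieri-Lang conjecture
then implies that, for each large $n$, the branch divisors of degree $n$ of such
covers over a number field are not Zariski dense.

Earlier results on unordered branch points mostly concern simply branched covers of
degree $d$. These spaces are unirational in every genus when $d\le5$ (see \cite{AC}),
and in many genera when $d=6$ \cite{Ge}. Farkas and Mullane \cite{FM} proved that the
stack has maximal Kodaira dimension when the branch points are \emph{ordered}, and
they observed that the unirational cases exclude a uniform statement without the
ordering. In Fried's program of modular towers \cite{Fr} the number of branch points
is fixed and the group grows. Here the group is fixed and the dimension grows.

The canonical class of a Hurwitz space is an explicit combination of boundary
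divisors. The main negative terms come from the collision of two branch points with
commuting monodromies. In a large simple group a given pair of points rarely has this
property, but with $n$ points the total loss is of order $n$, and the usual
comparison of intersection numbers fails. We instead add a multiple $t\kappa$ of the
log canonical class and let $t$ decrease to zero, keeping a bound on the logarithmic
derivative of the volume. The bound comes from letting a fixed number of points
collide and comparing their possible monodromies by means of the genus-zero
correlators of \cite{JK}. The argument is modeled on Rosenfeld's counting substitute
for the Lov\'asz local lemma \cite{Ro}.

Our hypothesis excludes small classes in groups of large rank, such as the $3$-cycles
in an alternating group, and we do not know whether the theorem holds for all classes
in all large simple groups.

\subsection{Conventions and notation}

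We work over $\C$. The group $G$ is finite, simple and non-abelian, and $\tG$ is its
Schur cover. For $0<\eta\le1$, a conjugacy class of $G$ is called
\emph{$\eta$-large} if the lifts $\tilde g\in\tG$ of its elements satisfy
\[
|\chi(\tilde g)|\le\chi(1)^{1-\eta}
\quad\text{for every irreducible character $\chi$ of $\tG$.}
\]
The number of branch points is $n$, and $N=n-3$.

Divisors have rational coefficients. We use the same symbol for a divisor, its
pullbacks, and its descent to a finite quotient. The letter $l$ denotes a
sufficiently divisible positive integer. On a projective variety of dimension $m$ we
put $\vol(L)=\lim m!\,h^0(lL)/l^m$, and on a disjoint union we add the volumes of the
components. For $X$ smooth, $\vol(K_X+M)$ does not change when $X$ is replaced by a
higher smooth model and $M$ by its pullback.

\section{Orbifold stable maps with unordered points}

\subsection{The Hurwitz spaces}

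By \cite[Prop.~2.1]{JK}, the fiber of $\M_{0,n}(\bg)$ over a smooth curve is the set
of tuples $(g_1,\dots,g_n)$ in $G$ with product $1$, up to conjugation. We consider
only tuples whose entries are nontrivial and generate $G$. The braid group acts by
\[
\sigma_i:(g_i,g_{i+1})\mapsto(g_ig_{i+1}g_i^{-1},\,g_i).
\]
Let $\tO$ be an orbit under braids and conjugation, and let $\cO=\tO/G$. This set
defines an irreducible variety $H_{\cO}$ of dimension $N$, finite over
$\mathcal M_{0,n}/S_n$. We call these varieties the \emph{Hurwitz spaces} of $G$.
They are the coarse spaces of the components of $\mathcal M_{0,n}(\bg)/S_n$ that
parametrize connected covers branched at all $n$ points.

\subsection{Components}

For each class $c$ of $G$ fix a class $\tilde c$ of $\tG$ above it. A \emph{lift} of
a tuple is a tuple above it with entries in the classes $\tilde c$. Braids act on
lifts and preserve their product. We use the Conway-Parker theorem in the following
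form \cite[Thm.~3.1]{Wo} (see also \cite[Appendix]{FV}). There is an $M=M(G)$ such
that two generating tuples, of arbitrary product, are braid equivalent provided that
they have lifts with the same product, and that every class occurs equally often in
both, either not at all or at least $M$ times.

We must also allow some classes to occur rarely. The following argument is of a
standard kind; compare \cite{FV,Ku}.

\begin{prop}\label{prop:components}
Let $n$ be sufficiently large in terms of $G$.
\begin{enumerate}
\item Two generating $n$-tuples in which every class occurs equally often, and which
have lifts with the same product, are braid equivalent.
\item The stabilizer of a generating $n$-tuple permutes transitively the strands
whose entries lie in a given class.
\end{enumerate}
\end{prop}

\begin{proof}
Suppose that $n-s>|G|^4$. We claim that braids which keep the first $s$ strands in
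place can replace the first $s$ entries of a lift by arbitrary conjugates, and can
make the remaining entries generate $G$.

Some class $c$ occurs more than $|G|^3$ times among the last $n-s$ entries, so some
$a\in c$ occurs more than $|G|^2$ times. Collect $|c|$ blocks $(a,\dots,a)$ of length
$\ord(a)$, leaving a copy of $a$ outside them. A block has central product in $\tG$.
It can therefore be moved past any other entry, or conjugated by it, without changing
that entry. The entries outside the blocks generate $G$, so we can make every element
of $c$ appear in a block, without changing the first $s$ entries. In particular the
last $n-s$ entries now generate $G$.

To conjugate the $i$th entry by an element of $c$, where $i\le s$, bring that element
to position $i+1$, apply $\sigma_i^{-2}$, and take its strand back. The first $i-1$
entries do not change. Since we can rebuild the blocks and repeat, and since $c$
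generates $G$, the claim follows by treating $i=1,\dots,s$ in turn.

For (1), move to the front the entries whose class occurs fewer than $M$ times, make
their lifts agree in the two tuples, and apply the Conway-Parker theorem to the
remaining entries. For (2), move two strands of the same class to the front and make
their entries equal. Then $\sigma_1$ fixes the tuple and exchanges them.
\end{proof}

\subsection{Correlators}

Fix $\eta$, and put $j=\lceil4/\eta\rceil$ and $k=3j$. We call $(g_1,\dots,g_k)$ the
\emph{head} of a tuple and $(g_{k+1},\dots,g_n)$ its \emph{tail}. The next
proposition is the only place where the classes are required to be large.

\begin{prop}\label{prop:heads}
Let $\eps>0$. Suppose that $|G|$ is sufficiently large in terms of $\eta$ and $\eps$,
that $n$ is sufficiently large in terms of $G$ and $\eta$, and that the classes
occurring in $\cO$ are $\eta$-large. Fix a tail and classes $c_1,\dots,c_k$, and
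consider the heads which complete this tail to an element of $\tO$. The number of
such heads in $c_1\times\dots\times c_k$ with $g_1g_2=g_2g_1$ is at most $\eps$ times
the number of such heads in $c_k\times\dots\times c_1$ which generate $G$.
\end{prop}

\begin{proof}
Let $\hG$ be the quotient of $\tG$ by the product of the central subgroups
$\{z: z\tilde c=\tilde c\}$, for the classes $c$ occurring in $\cO$. An element $g$ of
such a class has a unique lift $\hat g$ in the image of $\tilde c$. We may assume
that the first set of heads is nonempty. By Proposition~\ref{prop:components}, there
is then an $x\in\hG$ such that a head with the given classes completes the tail to an
element of $\tO$ if and only if $\hat g_1\cdots\hat g_k=x$ and the whole tuple
generates $G$.

Choose the entries independently and uniformly in their classes. The number of ways
to write $y\in\hG$ as a product of elements of $j$ given classes is, up to
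normalization, a genus-zero correlator of $\mathcal B\hG$. In the canonical basis of
\cite[\S4]{JK} it is given by Frobenius's formula
\[
\operatorname{Prob}(\hat g_1\cdots\hat g_j=y)=\frac1{|\hG|}\sum_\chi
\chi(1)\overline{\chi(y)}\prod_{i=1}^j\frac{\chi(\hat g_i)}{\chi(1)}.
\]
The terms with $\chi\ne1$ have total size at most $\sum_{\chi\ne1}\chi(1)^{-2}$. For
quasisimple groups this sum tends to zero with the order tending to infinity
\cite[Thm.~1.1]{LS3}. Hence the probability lies between $1/(2|\hG|)$ and
$3/(2|\hG|)$. It also follows that the least degree $d$ of a nontrivial character of
$G$ tends to infinity.

For fixed $g_2$, the proportion of $c_1$ which commutes with $g_2$ is
$\varphi(g_2)/\varphi(1)$, where $\varphi$ is the permutation character on $c_1$.
This is at most $|c_1|^{-1}+d^{-\eta}\le2d^{-\eta}$. Conditioning on the first $2j$
entries, we see that the first set of heads has probability at most
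$3d^{-\eta}/|\hG|$.

For the second set, split the head into three blocks of length $j$. At least half of
all pairs of elements generate $G$ when $G$ is large \cite{LS1}. So the products of
the first two blocks generate $G$ with probability at least $1/8$, and the second set
has probability at least $1/(16|\hG|)$. The ratio is at most $48d^{-\eta}$.
\end{proof}

\section{Valuations and the canonical class}

Write $B=\M_{0,n}$, and let $\delta_T$ be the boundary divisor that separates the
points in $T$ from the others. Let $\kappa=K_B+\sum\delta_T$, which is ample, and let
$\psi=\sum_i\psi_i$. We use the standard representatives (see \cite{KM})
\begin{equation}\label{eq:boundary}
\kappa=\sum_T\frac{(|T|-1)(n-|T|-1)}{n-1}\,\delta_T,\qquad
\psi=\sum_T\frac{|T|(n-|T|)}{n-1}\,\delta_T,
\end{equation}
in which each boundary divisor appears once, with $|T|\le n/2$, and
\begin{equation}\label{eq:psii}
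\psi_i=\sum_{T\ni i}\frac{(n-|T|)(n-|T|-1)}{(n-1)(n-2)}\,\delta_T,
\end{equation}
in which $2\le|T|\le n-2$. For $n\ge5$ we have $\kappa\le\psi\le3\kappa$.

\subsection{Valuations}

A \emph{valuation} $v$ is a valuation of an algebraic closure of $\C(B)$ whose
restriction to $\C(B)$ is a positive rational multiple of a divisorial valuation. Let
$a(v)\ge0$ be its log discrepancy with respect to $(B,\sum\delta_T)$, extended
homogeneously. We say that $v$ is \emph{integral} on a variety if it takes integer
values on the function field. We put $\theta_T=v(\delta_T)$. A \emph{cluster} of $v$
is a set $T$ with $|T|\le n/2$ and $\theta_T>0$. The stable curve at a general point
of the center of $v$ is denoted $C_v$.

Let $W$ be smooth, projective and generically finite over $B/S$, where
$S\subset S_n$. For a prime divisor $E$ on $W$, let $v_E$ extend $\ord_E$. A rational
section $s$ of $l\kappa$ is also an $l$-canonical form, and its order along $E$ as
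such a form is $v_E(s)+l(a(v_E)-1)$. Thus
\begin{equation}\label{eq:K}
K_W=\kappa+\sum_E\bigl(a(v_E)-1\bigr)E .
\end{equation}
Regular pluricanonical forms are logarithmic. So for $M$ pulled back from $B/S$, a
section $s$ of $l(K_W+M)$, viewed as a section of $l(\kappa+M)$, has $v(s)\ge0$ for
every $v$.

Suppose that $v$ is integral on $B/S_n$. Its inertia group contains a unique element
$\tau$ with $\tau f/f\equiv e^{2\pi iv(f)}$ for all $f\ne0$, and $v$ is integral on a
finite extension of $\C(B/S_n)$ exactly when $\tau$ fixes that extension. The image of
$\tau$ in $S_n$ is induced by an automorphism of $C_v$. The following lemma is an age
computation in the manner of \cite{HM}. Put $Q=420$.

\begin{lm}\label{lm:age}
Let $v$ be integral on $B/S_n$, with $a(v)<1$ and $n\ge20$.
\begin{enumerate}
\item If $\tau$ preserves a component $C_0$ of $C_v$, then at most seven marked points
retract to points of $C_0$ which $\tau$ moves.
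\item The values of $v$ on $\C(B)$ lie in $\frac1Q\Z$.
\item If $\tau$ moves the $i$th point, then $v(\psi_i)\ge1/(20Q)$ for the divisor
\eqref{eq:psii}.
\end{enumerate}
\end{lm}

\begin{proof}
Let the eigenvalues of $\tau$ on the logarithmic cotangent space of $B$ at $C_v$ be
$e^{2\pi i\alpha}$, with $0\le\alpha<1$. Their age is $\sum\alpha$. On a model where
$v$ has a divisor as its center, the logarithmic cotangent bundle has a
$\tau$-invariant basis at the generic point of that divisor. In this basis an
eigenform has coefficients of valuation at least $\alpha$. Taking the determinant
shows that $a(v)$ is at least the age. Forgetting a $\tau$-stable set of points
replaces the logarithmic cotangent space by a subspace, and cannot increase the age.

In (1), suppose that there are $s\ge8$ such points, and forget all the others. The
logarithmic cotangent space is an extension of the cotangent spaces of the moduli of
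the components and one line for each node. If $\tau$ cyclically permutes $e\ge2$
summands, its age on their sum is at least $(e-1)/2e\ge1/4$ times the dimension. If
$C_0$ survives, this applies to all the pieces away from $C_0$. It also applies to
$\bigoplus T_p^*C_0$, summed over the special points, which is the piece of $C_0$
together with $H^0(TC_0)^*$. The latter has dimension $3$ and age $1$, so
$a(v)\ge s/4-1\ge1$. If $C_0$ is contracted, it becomes a node whose branches are
exchanged, and $a(v)\ge(s-4)/4\ge1$. Both cases contradict $a(v)<1$.

For (2), suppose that $\tau$ has a cycle of length $s\ge8$, and forget the points
outside it. The automorphism then exchanges the branches at a node, or it preserves a
component and moves all of its special points. We have just excluded both cases. So
$\tau^{Q}=1$ in $S_n$.

For (3), let $C_0$ contain the $i$th point. Suppose that fewer than $n/4$ marked
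points retract to each point of $C_0$. Then $C_0$ is the only component with this
property, so $\tau$ preserves it and acts on it nontrivially, with two fixed points.
This contradicts (1). Hence $\theta_T>0$ for some $T\ni i$ with $|T|\le3n/4$. The
coefficient of $\delta_T$ in \eqref{eq:psii} is at least $1/20$, and (2) applies.
\end{proof}

\subsection{The canonical class}

Let $X$ be a smooth projective model of $H_{\cO}$ with a morphism to $B/S_n$. For a
prime divisor $E$ on $X$ write $\kappa_E$ and $\psi_E$ for its coefficients in the
divisors \eqref{eq:boundary}. By \eqref{eq:K}, we have $K_X=\sum K_E\,E$, where
\[
K_E=a(v_E)+\kappa_E-1 .
\]

\begin{prop}\label{prop:types}
Let $n>36Q$. Either $K_E\ge\psi_E/12$, or the clusters of $v_E$ are
\begin{enumerate}
\item[(a)] one pair, with $\theta_T\in\{\frac12,1\}$ and $a(v_E)=0$; or
\item[(b)] one triple with $\theta_T=\frac13$, or two pairs with $\theta_T=\frac12$.
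\end{enumerate}
In cases \textup{(a)} and \textup{(b)} we have $\frac12\le\psi_E\le2$ and
$K_E\ge-2\psi_E$. In case \textup{(b)} we have $K_E\ge-4\psi_E/n$.

Suppose moreover that the monodromy group over the component of $C_{v_E}$ containing
the points outside the clusters is $G$. Then the monodromies of the pair in
\textup{(a)} commute, and those within each cluster in \textup{(b)} are equal.
\end{prop}

\begin{proof}
Put $v=v_E$, $a=a(v)$ and $\lambda=\sum\theta_T(|T|-1)$, summed over the clusters.
Then $\lambda/3\le\kappa_E\le\lambda$. The first alternative holds whenever
$a+\frac34\kappa_E\ge1$, so we may assume that $a<1$ and $\lambda<4$. By
Lemma~\ref{lm:age}(2), every cluster has at most $4Q$ points, and all but $8Q$ of the
points lie on one component. By Lemma~\ref{lm:age}(1), $\tau$ acts trivially on that
component. Now $\kappa_E\ge\frac89\lambda$, so we may also assume that
$a+\lambda<\frac32$.

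Send three points of the large component to $0,1,\infty$, and let $x_1,\dots,x_N$ be
the other points. The logarithmic form $dx_1\wedge\dots\wedge dx_N$ vanishes to order
$|T|-1$ along $\delta_T$ for each cluster $T$. Hence $a+\lambda$ is the log
discrepancy of $v$ on the affine space with coordinates $x_i$. Since $\tau$ multiplies
the form by its sign, $a+\lambda$ lies in $\Z$ or in $\frac12+\Z$, according as $\tau$
is even or odd. Thus $a+\lambda\le1$. There is at least one cluster, since otherwise
$\tau$ fixes every point and $a\ge1$.

The log discrepancy is at least the sum of the values of $v$ on any system of linear
coordinates. Each maximal cluster is preserved by $\tau$. If it has $u$ points which
form $c$ cycles, then the span of the differences of its coordinates has an
eigenbasis. The values of $v$ on this basis are positive, and are determined modulo
$\Z$ by the eigenvalues, so they add up to at least $(u-c)/2+c-1$. Therefore
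$\sum(u+c-2)\le2$, summed over the maximal clusters. The possibilities for $(u,c)$ are
$(2,1)$, $(2,2)$, $(3,1)$, and $(2,1)$ twice. In each case the bound is an equality,
in the first case by parity. This gives (a) and (b). In case (b) we have
$K_E=\kappa_E-\lambda$, and the inequalities follow from \eqref{eq:boundary}.

A small loop around $E$ maps to the braid $\sigma_1$, $\sigma_1^2$,
$\sigma_1\sigma_2$ or $\sigma_1\sigma_3$, respectively, and it fixes the
corresponding tuple up to conjugation. It does not change the monodromy over the large
component. If that monodromy generates $G$, the tuple itself is fixed, and the last
assertion follows from the formula for $\sigma_i$.
\end{proof}

We say that $E$ has \emph{type} $0$ if $K_E\ge\psi_E/12$. Otherwise it has type $3$ if
the monodromy group over the large component is a proper subgroup of $G$. The
remaining divisors have type $1$ in case (a) and type $2$ in case (b). Let $D$ be the
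sum of the divisors of type $1$.

\subsection{The Hodge index theorem}

We control types $2$ and $3$ by applying the Hodge index theorem to the ramification
curves of a family of covers. This is close to Nori's use of it in \cite{No}.

\begin{prop}\label{prop:hodge}
Let $n$ be sufficiently large in terms of $G$, let $P$ be a nef divisor on $X$, and
let $\gamma=P^{N-1}$. Then
\[
\gamma\cdot\psi\le50\,\gamma\cdot K_X+300\,\gamma\cdot D .
\]
\end{prop}

\begin{proof}
By continuity we may assume that $\gamma$ is a general complete intersection curve.
After a finite base change it carries a family of admissible $G$-covers \cite{ACV},
with total space $Y$. The quantities below are all multiplied by the degree of the
base change, which we suppress.

Let $c_i$ be the class at the $i$th point, and let $e_i$ be the order of its elements.
For $g\in c_i$, let $R_{i,g}$ be $e_i$ times the locus of points of $Y$ over the $i$th
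section whose distinguished inertia generator is $g$. These curves are disjoint. Each
has degree $|G|/|c_i|$ on the fibers and self-intersection
$-(|G|/|c_i|)\deg\psi_i$. Give $\mathbb R[G]$ the metric in which $G$ is orthonormal,
and put
\[
u_g=g-\frac1{|c_i|}\sum_{h\in c_i}h,\qquad Z=\sum_{i,g}R_{i,g}\otimes u_g .
\]
Then $Z$ has degree zero on the fibers, and $Z^2\ge-|G|\,\gamma\cdot\psi$.

Let $C_0$ be a component of the rational curve over a point of $\gamma\cap E$. Let
$\Gamma$ be a component of the cover above it, with stabilizer $H$. Then
\[
Z\cdot\Gamma=|H|\,w,\qquad \Gamma^2=-|H|\sum\theta_T^{-1},
\]
where the sum is over the nodes on $C_0$. Here $w$ is the projection to the
$H$-invariants, for the conjugation action, of $\sum u_{g_i}$, taken over the marked
points on $C_0$ with $g_i\in H$. The $[G:H]$ translates of $\Gamma$ are disjoint. By
the Hodge index theorem, $Z$ plus any vertical divisor has nonpositive square.
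Optimizing the coefficients of the translates gives
\begin{equation}\label{eq:height}
\gamma\cdot\psi\ge\sum_{C_0}\frac{\|w\|^2}{\sum\theta_T^{-1}}
\end{equation}
for any collection of disjoint components $C_0$ of singular fibers.

If $E$ has type $2$, use the components carrying the clusters. There $w=|T|\,u_g$, and
$\|u_g\|^2\ge3/4$. A triple contributes at least $9/4$, with $\psi_E\le1$, and two
pairs contribute at least $3$, with $\psi_E\le2$. So the contribution is at least
$\frac32\psi_E$.

If $E$ has type $3$, use the large component. No nontrivial class is contained in $H$,
so the scalar product of $w$ with $\sum_{h\in H}h$ is at least $(n-4)/|G|$. The
contribution is at least $(n-4)^2/(4|G|^3)$, which exceeds $1000\,\psi_E$ for large
$n$.

Write $\Sigma=\gamma\cdot\psi=\Sigma_0+\dots+\Sigma_3$, where $\Sigma_i$ is the sum of
$\psi_E\,\gamma\cdot E$ over the divisors of type $i$. We have shown that
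$\Sigma_2\le\frac23\Sigma$ and $\Sigma_3\le\Sigma/1000$. By
Proposition~\ref{prop:types},
\[
\gamma\cdot K_X\ge\tfrac1{12}\Sigma_0-2\Sigma_1-\tfrac4n\Sigma_2-2\Sigma_3
\ge\tfrac1{50}\Sigma-3\Sigma_1 .
\]
Since $\Sigma_1\le2\,\gamma\cdot D$, the proposition follows.
\end{proof}

\section{Volumes and collisions}

The group $G$ plays no role in this section.

\subsection{Volumes}

We recall \cite[Thms.~A and B]{BFJ}. On a smooth projective variety of dimension $m$
the volume is continuously differentiable on the big cone. Its derivative at $L$ is
$m\langle L^{m-1}\rangle$, where $\langle L^{m-1}\rangle$ is a curve class, equal to
$L^{m-1}$ when $L$ is nef. For a prime divisor $S$, the image of $H^0(lL)$ in
$H^0(S,lL)$ has dimension
\begin{equation}\label{eq:restricted}
\bigl(\langle L^{m-1}\rangle\cdot S\bigr)\,l^{m-1}/(m-1)!+o(l^{m-1}).
\end{equation}
Homogeneity gives $\langle L^{m-1}\rangle\cdot L=\vol(L)$. Since $\vol^{1/m}$ is
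concave on the big cone, for $M$ nef we have
\begin{equation}\label{eq:concave}
\vol(L+M)\le\vol(L)\exp\bigl(m\,\langle L^{m-1}\rangle\cdot M/\vol(L)\bigr).
\end{equation}

Suppose that $P$ is nef, $L-P$ is effective, and $\vol(P)=\vol(L)$. Then
$\langle L^{m-1}\rangle=P^{m-1}$, because $\vol(L+\xi)\ge\vol(P+\xi)$ for all $\xi$,
with equality at $\xi=0$. These hypotheses are preserved by generically finite
pullback.

We also need the following form of the lower semicontinuity of plurigenera; compare
\cite{Ta}.

\begin{lm}\label{lm:semi}
Let $\cX$ be a normal variety, projective and surjective over a smooth curve, with
irreducible general fiber $F$. Let $M$ be a relatively nef $\Q$-Cartier divisor, and
let $Y_1,\dots,Y_s$ be distinct components of one fiber. Then, on resolutions of $F$
and the $Y_i$,
\[
\sum_i\vol(K_{Y_i}+M)\le\vol(K_F+M).
\]
\end{lm}

\begin{proof}
We may assume that $\cX$ and $Y=\sum Y_i$ are smooth. We may also assume that $M$ is
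relatively ample and $K_F+M$ is big. Indeed, we can add $u$ times an ample divisor to
$M$ and let $u$ decrease, either to zero or to the value where the right side
vanishes.

Represent $M$ by a general divisor with small coefficient, so that $(\cX,Y+M)$ is
plt. Since $M$ is ample, $L=K_{\cX}+Y+M$ is also the log canonical class of a klt pair
with big boundary. By \cite{BCHM}, a minimal model program for $L$ over the curve ends
with a model on which $L$ is nef.

Let $\cX'$ be any model in this program on which $Y_i$ has a birational transform
$Y_i'$. By the negativity lemma, on a common resolution the pullback of the transform
$M'$ exceeds that of $M$ by an effective divisor exceptional over $\cX'$. By
adjunction, $(K_{\cX'}+Y')|_{Y_i'}-K_{Y_i'}$ is effective. Since birational pushforward
does not decrease volume,
\[
\vol(K_{Y_i}+M)\le\vol(L'|_{Y_i'}).
\]
If the next step contracts $Y_i'$, then $Y_i'$ is covered by $L'$-negative curves, and
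this volume is zero. On the last model the right sides add up to at most the top
self-intersection of $L'$ on a fiber, which is $\vol(K_F+M)$.
\end{proof}

\subsection{Covers of configuration spaces}

Let $m\ge20$ and $B_m=\M_{0,m+3}$, with marked points $\infty,x_1,\dots,x_m,0,1$. The
class $\psi_\infty$ defines Kapranov's morphism $[1:x_1:\dots:x_m]$ to $\PP^m$
\cite{Ka}. In this subsection we represent it by the pullback $\Psi$ of the hyperplane
at infinity, so that $v(\Psi)=\max(0,-v(x_1),\dots,-v(x_m))$.

Let $\delta=\sum_i\delta_{\{\infty,i\}}$. It is the scheme-theoretic preimage of the
$m$ coordinate points at infinity. Its components are disjoint copies of $B_{m-1}$, on
which $\kappa$, $\psi_\infty$ and $-\delta$ restrict to $\kappa$, $0$ and
$\psi_\infty$.

Let $\Pi_m$ be the fundamental group of the space of $m$ unordered points in
$\C\smallsetminus\{0,1\}$. A finite $\Pi_m$-set $\Omega$ defines a cover of this
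space. Let $W_m(\Omega)$ be a smooth projective model of it with a morphism to
$B_m/S_m$. Fix a rational $t\in[0,9]$, and for $b\ge0$ put
\[
L_m(b)=K_{W_m(\Omega)}+t\kappa+b\psi_\infty,\qquad
V_m(\Omega,b)=\vol(L_m(b))/m! .
\]
The number $V_m(\Omega,b)$ is additive in $\Omega$. If $\Omega'\to\Omega$ is $d$ to
one, then $V_m(\Omega',b)\ge d\,V_m(\Omega,b)$.

Adding a point $x_m$ near $\infty$ gives a homomorphism $\Pi_{m-1}\to\Pi_m$, whose
image commutes with the loop $\ell$ of $x_m$ around $\infty$. Choose $r$ so that
$\ell^r$ acts trivially on $\Omega$, and put $z=1/x_m$. Near $z=0$ the cover is
bimeromorphic to
\begin{equation}\label{eq:local}
\bigl(W_{m-1}(\Omega)\times\{\text{disc with coordinate }z^{1/r}\}\bigr)/\boldsymbol\mu_r ,
\end{equation}
where $\boldsymbol\mu_r$ acts on the first factor through $\ell$. We choose the model
$W_{m-1}(\Omega)$ to be equivariant. The prime divisors $S$ of $W_m(\Omega)$ which
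dominate $\delta$ correspond to the orbits $\Omega_S$ of
$\Pi_{m-1}\times\langle\ell\rangle$.

View a section of $lL_m(b)$ as a section of $l((1+t)\kappa+b\psi_\infty)$. Along $S$
it has a leading term $fz^\mu$, with $\mu\ge0$ in $\frac1r\Z$. The coefficient $f$ is
an eigenvector of $\ell$, and its eigenvalue determines $\mu$ modulo $\Z$.

\begin{lm}\label{lm:leading}
The coefficient $f$ is a section of $lL_{m-1}(b')$ on $W_{m-1}(\Omega_S)$ whenever
$b'\ge\mu/l+Q$.
\end{lm}

\begin{proof}
Away from $\Psi$, the product in \eqref{eq:local} is smooth and, near $z=0$, maps
holomorphically to $B_m/S_m$ and meromorphically to $W_m(\Omega)$. The section pulls
back to a holomorphic twisted pluricanonical form on it. So $f$ is regular there.

Since $-\delta$ restricts to $\psi_\infty$, the coefficient $f$ is a regular section
of $l(1+t)\kappa+\mu\Psi$. Let $E\subset W_{m-1}(\Omega_S)$ be a prime divisor with
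$v_E(\Psi)>0$. As a section of $l((1+t)\kappa+b'\Psi)$, the coefficient vanishes along
$E$ to order at least $lQ\,v_E(\Psi)$. This is at least $l(1-a(v_E))$ by
Lemma~\ref{lm:age}(2), and \eqref{eq:K} applies.
\end{proof}

The next two propositions compare $V_m$ and $V_{m-1}$ in both directions. Their
constants depend on neither $m$ nor $\Omega$.

\begin{prop}\label{prop:upper}
Let $\Omega'\subset\Omega$ be stable under $\Pi_{m-1}$ and $\ell$. Suppose that, on
each component of the pullback of $W_m(\Omega)$ to $B_m$, there are at least $m/3$
indices $i$ for which all divisors dominating $\delta_{\{\infty,i\}}$ come from orbits
in $\Omega'$. Then
\[
V_m(\Omega,b)\le(3b+30)\,V_{m-1}(\Omega',3b+31+Q).
\]
\end{prop}

\begin{proof}
On a general fiber of the morphism which forgets $\infty$, both $\kappa$ and
$\psi_\infty$ have degree $m$, and each $\delta_{\{\infty,i\}}$ has degree one. Hence a
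section of $lL_m(b)$ with $\mu>l(3b+30)$ along every $S$ with
$\Omega_S\subset\Omega'$ vanishes on every curve above such a fiber, and is zero.

Filter the sections by their orders along these divisors. The leading coefficients
with $\mu$ in an interval $[i,i+1)$ lie in different eigenspaces of $\ell$. By
Lemma~\ref{lm:leading}, it follows that
\[
h^0(lL_m(b))\le\bigl(l(3b+30)+1\bigr)\,
h^0\bigl(W_{m-1}(\Omega'),\,lL_{m-1}(3b+31+Q)\bigr).
\]
Divide by $l^m$ and let $l$ grow.
\end{proof}

\begin{prop}\label{prop:lower}
We have $V_{m-1}(\Omega,b)\le V_m(\Omega,2b+6)$.
\end{prop}

\begin{proof}
We may assume that $\Omega$ is transitive. Blow up $B_m\times\mathbb A^1$ along
$\delta\times0$, with exceptional divisor $\mathcal E$, and let $u$ be the coordinate
on $\mathbb A^1$. The class $2\psi_\infty-\mathcal E$ is generated by the sections
$1$, $x_i$, $x_ix_{i'}$ for $i\ne i'$, and $ux_i^2$. Thus
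\[
M=t\kappa+(b+3)(2\psi_\infty-\mathcal E)
\]
is relatively nef. Let $\cX$ be the normalization of the quotient of the blowup by
$S_m$ in the field $\C(W_m(\Omega))(u^{1/r})$. On a resolution of its general fiber,
$K+M$ is $L_m(2b+6)$.

The component of $\mathcal E$ over $\delta_{\{\infty,m\}}$ has coordinates
$x_1,\dots,x_{m-1}$ and $y=ux_m$. By \eqref{eq:local}, the part of the special fiber of
$\cX$ above $\mathcal E$ is birational to
\[
Y=\bigl(W_{m-1}(\Omega)\times\mathbb G_m\bigr)/\boldsymbol\mu_r ,
\]
where $y^{1/r}$ is the coordinate on $\mathbb G_m$. Dividing the generating sections by
$x_m$ and setting $u=0$ leaves $1,x_1,\dots,x_{m-1},y$. So $M$ restricts to
$t\kappa+(b+3)\Psi'$, where $v(\Psi')=\max(v(\Psi),-v(y))$.

Let $f$ be a section of $lL_{m-1}(b)$ which is an eigenvector of $\ell$. There are $l$
values of $\mu\in[l,2l)$ for which
\[
f\,y^\mu\,(dy/y)^l
\]
is invariant under $\boldsymbol\mu_r$. We claim that these are sections of $l(K+M)$ on
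a smooth projective model of $Y$. Let $v$ be the valuation of a prime divisor on such a
model. If $v(y)=0$, then $v$ has a center on the smooth variety $Y$, and the form is
regular there. Otherwise $|v(y)|\ge1$, since $y$ is a function on $Y$. The form
$f\,(dy/y)^l$ is logarithmic, so the order of our section is at least
\[
-l+\mu\,v(y)+3l\max(0,-v(y))\ge0 .
\]
This proves the claim. Hence $\vol(K_Y+M)/m!\ge V_{m-1}(\Omega,b)$, and
Lemma~\ref{lm:semi} completes the proof.
\end{proof}

\section{The Kodaira dimension}

\subsection{Commuting pairs}

We return to $X$. Put $L_t=K_X+t\kappa$, and whenever $L_t$ is big put
\[
A(t)=\langle L_t^{N-1}\rangle\cdot\psi\,/\vol(L_t).
\]
Up to the factor $N$, this is the logarithmic derivative of the volume in the
direction $\psi$. It is therefore continuous in $t$ and independent of the model $X$.

Fix a rational $t\in(0,9]$ for which $L=L_t$ is big. Since $\kappa$ is semiample, the
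section ring of $L$ is finitely generated \cite{BCHM}. So we may choose $X$ with a nef
divisor $P$ such that $L-P$ is effective and $\vol(P)=\vol(L)$. Let
$\gamma=P^{N-1}=\langle L^{N-1}\rangle$.

\begin{prop}\label{prop:key}
There is a constant $C$, depending only on $\eta$, such that under the hypotheses of
Proposition~\ref{prop:heads},
\[
\gamma\cdot D\le\eps\,C\,e^{CA(t)}\vol(L).
\]
\end{prop}

\begin{proof}
For a class $c$ which occurs $n_c>0$ times, let $\psi_c$ be the sum of the $\psi_i$
over the points of that class. It is a divisor class on $X$. Call $c$, its elements,
and the corresponding points \emph{light} if
\[
\gamma\cdot\psi_c/n_c\le2\,\gamma\cdot\psi/n .
\]
At least $n/2$ of the points are light.

Place the first point at $\infty$ and the last two at $0$ and $1$. Then $\cO$ is a
$\Pi_N$-set, and $W_N(\cO)$ is birational to $X\times_{B/S_n}B/S_N$. We choose this
model with a morphism $\rho$ to $X$, which has degree less than $n^3$. The group
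$\Pi_{n-i-2}$ acts by braids on the last $n-i$ strands, and leaves $g_1,\dots,g_i$
unchanged. Define subsets of $\cO$ by
\begin{align*}
\Omega^+&:\quad g_1,\ g_{n-1},\ g_n\text{ are light};\\
\Omega_i&:\quad g_1g_2=g_2g_1,\ \text{ and }g_3,\dots,g_i,\ g_{n-1},\ g_n
\text{ are light}\qquad(2\le i\le k).
\end{align*}
These are stable under $\Pi_N$ and $\Pi_{n-i-2}$, respectively. Put $m=n-k-2$. Below,
the constants $b_i$ and $C_1$ depend only on $k$. The proof is a chain of five
inequalities.

\smallskip
\emph{Restricting to $D$.} Let $E$ have type $1$. Consider the divisors $S$ of
$W_N(\cO)$ which dominate $E$, and for which $\infty$ belongs to the colliding pair,
while $0$ and $1$ are light points outside it. Their degrees over $E$ add up to at
least $(n/2-2)(n/2-3)\ge n^2/5$. Each of them dominates $\delta$, and
$\Omega_S\subset\Omega_2$ by Proposition~\ref{prop:types}.

A section of $l\rho^*L$ is a section of $lL_N(0)$. By \eqref{eq:K}, its restriction to
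$S$ is its coefficient of order $\mu=l/\theta_T\le2l$, and there are no terms of lower
order. Apply Lemma~\ref{lm:leading} and \eqref{eq:restricted}, and sum over $S$ and
$E$. This gives
\begin{equation}\label{eq:1}
\frac{n^2}{5}\,\frac{\gamma\cdot D}{(N-1)!}\le V_{N-1}(\Omega_2,Q+2).
\end{equation}

\smallskip
\emph{Absorbing points.} For $i<k$ and $n$ large, at least a third of the $n-i-2$
moving points are light. So Proposition~\ref{prop:upper} applies to
$\Omega_{i+1}\subset\Omega_i$, and after $k-2$ steps we obtain
\begin{equation}\label{eq:2}
V_{N-1}(\Omega_2,Q+2)\le C_1V_m(\Omega_k,b_1).
\end{equation}

\smallskip
\emph{Exchanging heads.} Let $\Omega^*\subset\Omega^+$ consist of the tuples whose head
generates $G$, and denote preimages in $\tO$ by a tilde. The group $\Pi_m$ acts only on
tails. So $\widetilde\Omega_k$ and $\widetilde\Omega^*$ are disjoint unions of copies
of $\Pi_m$-orbits of tails, one copy for each permitted head. If
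$c_1\times\dots\times c_k$ contains a head permitted in $\widetilde\Omega_k$, then $c_k$
is light. Proposition~\ref{prop:heads} therefore shows that each orbit of tails occurs
in $\widetilde\Omega_k$ at most $\eps$ times as often as in $\widetilde\Omega^*$.

The map $\widetilde\Omega_k\to\Omega_k$ is $|G|$ to one. Since $G$ acts freely on
generating heads, $\widetilde\Omega^*$ is a disjoint union of $|G|$ copies of the
$\Pi_m$-set $\Omega^*$. Hence
\begin{equation}\label{eq:3}
V_m(\Omega_k,b_1)\le\frac{V_m(\widetilde\Omega_k,b_1)}{|G|}
\le\frac{\eps\,V_m(\widetilde\Omega^*,b_1)}{|G|}\le\eps\,V_m(\Omega^+,b_1).
\end{equation}

\smallskip
\emph{Releasing points.} Applying Proposition~\ref{prop:lower} $k-1$ times gives
\begin{equation}\label{eq:4}
V_m(\Omega^+,b_1)\le V_N(\Omega^+,b_2).
\end{equation}

\smallskip
\emph{Forgetting the three markings.} Let $W$ be a component of $W_N(\Omega^+)$, and
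let $\Theta=\psi_\infty+\psi_0+\psi_1$, represented by \eqref{eq:psii}. Let $s$ be a
section of $lL_N(b_2)$ on $W$. We claim that its product with the canonical section of
$20Ql\,\Theta$ is a section of $l(\rho^*L+b_2\psi_\infty+20Q\,\Theta)$.

It suffices to check this at the prime divisors of the normalization of $X$ in
$\C(W)$. Let $v$ be the valuation of one of them, normalized to extend the order along
its image in $X$. By \eqref{eq:K}, we need
\[
v(s)+20Ql\,v(\Theta)\ge l\,(1-a(v)).
\]
If $v$ is integral on $W$, then $v(s)$ alone satisfies this. Otherwise $\tau$ moves one
of the three marked points. Then either $a(v)\ge1$, or $20Q\,v(\Theta)\ge1$ by
Lemma~\ref{lm:age}(3). As $v(s)\ge0$, the claim follows.

By Proposition~\ref{prop:components}(2), the pushforward to $X$ of each summand of
$\Theta$ is $(\deg\rho|_W)\,\psi_c/n_c$ for a light class $c$. Hence
\[
(\rho^*P)^{N-1}\cdot\Theta\le(\deg\rho|_W)\,6A(t)\vol(L)/n .
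\]
Put $b_3=b_2+20Q$, apply \eqref{eq:concave} to $\rho^*L$ and $b_3\Theta$, and sum over
the components $W$. This gives
\begin{equation}\label{eq:5}
V_N(\Omega^+,b_2)\le n^3e^{6b_3A(t)}\vol(L)/N! .
\end{equation}

The proposition follows from \eqref{eq:1}--\eqref{eq:5}, since $n/N$ is bounded.
\end{proof}

\subsection{General type}

\begin{thm}\label{thm:main}
Let $0<\eta\le1$. For all but finitely many finite non-abelian simple groups $G$ there
is an $n_0$ such that every Hurwitz space of $G$ with $n\ge n_0$ branch points and
$\eta$-large inertia classes is of general type. On a smooth projective model $X$ we
have
\[
\vol(K_X)\ge e^{-459(n-3)}\vol(\kappa).
\]
\end{thm}

\begin{proof}
Choose $\eps$ with $300\,\eps\,Ce^{52C}\le1$, where $C$ is the constant of
Proposition~\ref{prop:key}. This choice depends only on $\eta$. Take $G$, and then $n$,
large enough for the preceding propositions.

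By Proposition~\ref{prop:types} we have $K_X\ge-2\psi$, so $L_9\ge\psi\ge\kappa$. Thus
$L_9$ is big and $A(9)\le1$. Let $t_0\ge0$ be the infimum of the positive $t$ for which
$L_t$ is big. For rational $t\in(t_0,9]$ we have
$\gamma\cdot K_X\le\gamma\cdot L_t=\vol(L_t)$. Propositions~\ref{prop:hodge}
and~\ref{prop:key} therefore give
\[
A(t)\le50+300\,\eps\,Ce^{CA(t)} .
\]
So $A(t)$ does not lie in $(51,52]$. By continuity, $A(t)\le51$ on all of $(t_0,9]$.
Since $\kappa\le\psi$, on this interval we have
\[
\frac{d}{dt}\log\vol(L_t)\le51N .
\]
Integrating gives $\vol(L_{t_0})\ge e^{-459N}\vol(L_9)>0$. Bigness is an open
condition, so $t_0=0$, and the theorem follows.
\end{proof}

\begin{crl}\label{crl:groups}
In each of the following cases, all but finitely many of the indicated Hurwitz spaces
of $G$ are of general type.
\begin{enumerate}
\item The group $G$ is of Lie type and sufficiently large in terms of $\alpha>0$, and
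the inertia classes have at least $|G|^\alpha$ elements.
\item The group $G$ is of Lie type over a field which is sufficiently large in terms of
the rank, and the inertia classes are arbitrary.
\item The group $G$ is $A_d$ with $d$ sufficiently large, and the inertia elements have
at most $\sqrt d$ cycles.
\end{enumerate}
\end{crl}

\begin{proof}
For each $n$ there are finitely many Hurwitz spaces, so it suffices to find a uniform
$\eta$. Larsen and Tiep \cite{LT} prove that there is an absolute constant $c>0$ with
\[
|\chi(g)|\le\chi(1)^{1-c\log|g^H|/\log|H|}
\]
for every quasisimple group $H$ of Lie type, every irreducible character $\chi$, and
every $g\in H$. Since $|\tG|\le|G|^2$, this gives (1). In bounded rank every nontrivial
class has at least $|G|^\alpha$ elements, with $\alpha>0$ depending only on the rank.
This gives (2).

In (3), the characters of $S_d$ satisfy $|\chi(g)|\le\chi(1)^{3/4+o(1)}$, because $g$
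has at most $\sqrt d$ fixed points \cite[Thm.~1.3]{LaS}. The irreducible characters of
$\tG$ which are not restrictions of these are the spin characters and the halves of
the characters of self-conjugate partitions. Their degrees grow exponentially in $d$,
by Schur's classification and \cite[Prop.~2.4]{LS2}, respectively. On the other hand
$|\chi(\tilde g)|^2$ is at most the order of the centralizer, which is at most
$2d^{\sqrt d}$. So we may take $\eta=1/5$.
\end{proof}

\subsection{Regular Galois extensions}

The Bombieri-Lang conjecture asserts that the rational points of a
positive-dimensional variety of general type over a number field are not Zariski
dense.

\begin{crl}
Let $G$ be as in Corollary~\ref{crl:groups}\textup{(2)}, and let $n$ be sufficiently
large. In a family of connected $G$-covers of $\PP^1$ over a unirational base, with $n$
branch points, the branch divisors are not Zariski dense in
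$\operatorname{Sym}^n\PP^1$. If the Bombieri-Lang conjecture holds, the same is true of
the branch divisors of all the geometrically connected $G$-covers with $n$ branch
points defined over a given number field.
\end{crl}

\begin{proof}
There are finitely many Hurwitz spaces with $n$ branch points. Each is of general type,
is defined over a number field, and is finite over $\mathcal M_{0,n}/S_n$. A set of
covers with dense branch divisors is dense in one of them.
\end{proof}

\begin{rem}
Some hypothesis on the group is necessary, as the simply branched covers of degree at
most $5$ show. The value of $\eps$ in the proof is extremely small, and we have made no
attempt to find the smallest groups for which the theorem holds.
\end{rem}

\end{document}
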